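\documentclass[11pt]{scrartcl}
\usepackage[a4paper, total={16cm, 24cm}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage{natbib}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\T}{\mathbb{T}}
\newcommand{\poly}{\operatorname{poly}}

\title{The Probe Complexity of Maximal Independent Set and Maximal Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider local computation algorithms (LCAs) for maximal independent set and maximal matching on $n$-vertex graphs of maximum degree $\Delta$. Two incomparable bounds are known: $\Delta^{O(\Delta)}\log^* n$ probes deterministically, and $\poly(\Delta)\log n$ probes with randomization. It has been open whether $\poly(\Delta)\log^* n$ probes suffice. We prove that they do not, and that the best possible factor in front of $\log^* n$ is $2^{\Theta(\Delta)}$.
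For the upper bound, we give a deterministic LCA for an acyclic orientation in which every vertex reaches at most $2^{\Delta+o(\Delta)}$ vertices. This is a local version of a recent construction of Koana, Oh, and Yoneda.
For the lower bound, we show that every LCA for either problem, even an adaptive and randomized one, needs $\Omega(\min\{2^{\Delta/18},\,\log n/(\log\log n)^2\})$ probes. Hence the factor $\log n$ in Ghaffari's $\poly(\Delta)\log n$ bound is optimal up to a power of $\log\log n$, and the randomized probe complexity of both problems is $\min\{2^\Delta,\log n\}^{\Theta(1)}$ whenever $\log^* n\le\Delta\le\log n$.
\end{abstract}

\section{Introduction}

A local computation algorithm (LCA) gives access to a solution of a graph problem without ever constructing it \citep{rubinfeld2011}. Asked about one vertex or edge, it probes a few adjacency lists and reports the corresponding part of the solution. It remembers nothing between queries, yet all its answers must fit together. The standard benchmarks for this model are maximal independent set (MIS) and maximal matching.

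As an example, suppose that a large network of transmitters is to switch on a maximal set of stations that do not interfere, and that each station must work out its own status. If the stations are ranked, a station can switch on exactly when none of its higher-ranked neighbors does. To apply this rule, it consults those neighbors, then their higher-ranked neighbors, and so on. The cost is thus governed by the number of vertices reachable in an acyclic orientation. This number grows quickly. If a station of level $i$ waits for one station of each level below $i$, then the cost can double with every level.

For $n$-vertex graphs of maximum degree $\Delta$, orientations of this kind give deterministic LCAs with $\Delta^{O(\Delta)}\log^* n$ probes \citep{even2018,levimedina2017}. Whether the dependence on $\Delta$ can be made polynomial was one of the early questions about the model \citep{mansour2012,levi2017}. \citet{ghaffari2022} achieved this with a randomized LCA that uses $\poly(\Delta)\log n$ probes, at the price of replacing $\log^* n$ by $\log n$. The known lower bounds are all consistent with an LCA that uses $\poly(\Delta)\log^* n$ probes and so has the advantages of both.

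This leaves two questions. What is the best dependence on $\Delta$ if the dependence on $n$ is to be $\log^* n$? What is the best dependence on $n$ if the dependence on $\Delta$ is to be polynomial?

\paragraph{Our Contributions}
For both problems, the answer to the first question is $2^{\Theta(\Delta)}$, and the answer to the second is $\log n$ up to a power of $\log\log n$. Table~\ref{tab:summary} lists the bounds.

Section~\ref{sec:upper} gives a deterministic LCA for MIS with $2^{\Delta+o(\Delta)}\log^* n$ probes. We start from an idea that \citet{koana2026} used for stable colorings. They arrange the vertices in layers so that the number of reachable vertices at most doubles from one layer to the next, and obtain an acyclic orientation in which no vertex reaches more than $2^\Delta$ vertices. Each of their layers is a maximal independent set of a subgraph, so the construction cannot itself serve as an MIS algorithm. We run many short copies of it side by side. Filling one layer in all copies at once becomes a list-coloring problem with slack, which can be solved much faster than MIS.

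Section~\ref{sec:lower} shows that exponential growth cannot be avoided by any method until the number of probes is nearly $\log n$. The bound holds for adaptive randomized algorithms that may probe any vertex, receive a whole adjacency list per probe, and succeed with probability only $2/3$. For maximal matching, it holds on forests. We regard the answers of the algorithm as polynomials over $\F$ in the edge indicators. A duality argument lets us charge each edge to one of its endpoints, and a vertex can be charged only twice for each doubling of the degree of the polynomials.

\begin{table}[t]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
Bound & Algorithms & Probes & Reference\\
\midrule
Upper & deterministic & $\Delta^{O(\Delta^2)}\log^* n$ & \citet{even2018}\\
Upper & deterministic & $\Delta^{O(\Delta)}\log^* n$ & \citet{levimedina2017}\\
Upper & randomized & $\poly(\Delta)\log n$ & \citet{ghaffari2022}\\
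Upper & deterministic & $2^{\Delta+o(\Delta)}\log^* n$ & Corollary~\ref{cor:upper}\\
\midrule
Lower & randomized & $\Omega(\Delta)$ & \citet{parnas2007}\\
Lower & randomized & $\Omega\bigl(\min\{2^{\Delta/18},\frac{\log n}{(\log\log n)^2}\}\bigr)$ & Corollary~\ref{cor:lower}\\
\bottomrule
\end{tabular}
\caption{Probe complexity of MIS. The same bounds hold for maximal matching, with different constants in the exponents.}
\label{tab:summary}
\end{table}

\paragraph{Related Work}
Orientations with few reachable vertices were introduced to LCAs by \citet{even2018}, and we use their simulation of greedy algorithms. Random rankings give $2^{O(\Delta)}$ probes in expectation \citep{nguyen2008} and $2^{O(\Delta)}\poly(\log n)$ probes for all queries simultaneously \citep{reingold2016}. For maximal matching, a deterministic bound of $2^{O(\Delta)}\log^* n$ can also be derived from the coloring LCA of \citet{fraigniaud2016}, because an edge meets at most two edges of each color in a proper edge coloring. Vertex colorings have no such property, and our upper bound is aimed at MIS.

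Much less is known about lower bounds. \citet{levi2017} pointed out that the only available bound in terms of the degree was the linear one that follows from \citet{parnas2007}. \citet{feige2018} prove lower bounds for graphs of unbounded degree. Distributed lower bounds, such as the $\Omega(\log^* n)$ bound of \citet{linial1992}, can be transferred to LCAs \citep{goos2016}, but a bound of $t$ rounds gives only about $t$ probes. Since our problems can be solved in $O(\Delta+\log^* n)$ rounds, and this is tight \citep{balliu2021}, the transfer cannot give more than a linear dependence on $\Delta$. \citet{brandt2021} prove an $\Omega(\log n)$ bound for the Lov\'asz local lemma, which, unlike our problems, is already hard for constant $\Delta$. \citet{azarmehr2025} prove superpolynomial bounds for \emph{non-adaptive} LCAs, and remark that it is unclear how to apply round elimination even to those.

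Our lower bound borrows from three sources. The charging of edges to scales is modeled on the round-elimination proof of \citet{balliu2021}, with one doubling of the degree in place of one round. The idea of playing a game on each edge and combining the winning strategies at a vertex is due to \citet{marks2016}. We replace strategies by polynomials with a prescribed leading monomial, as suggested by the lex game of \citet{felszeghy2006}. In addition, we neutralize far probes by hiding the instance among random identifiers, following \citet{goos2016}.

\section{Preliminaries}

We write $[t]=\{1,\ldots,t\}$ and take logarithms to base $2$. Input graphs are simple, have vertex set $[n]$, and have maximum degree at most $\Delta$, where $\Delta\ge2$. The neighborhood of $v$ is $N(v)$. The \emph{reach} of an acyclic orientation is the maximum, over all $v$, of the number of endpoints of directed paths that start at $v$, the trivial path included.

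An LCA knows $n$ and $\Delta$. A \emph{query} is a vertex in the case of MIS, and an edge of the graph in the case of maximal matching. The LCA must say whether the query belongs to the solution. To do so, it adaptively makes \emph{probes} $(v,i)$, with $v\in[n]$ arbitrary, each of which returns the $i$th neighbor of $v$ if there is one. Its behavior depends only on the query, the replies to its probes, and a random string shared by all queries. It \emph{succeeds with $q$ probes} if no query takes more than $q$ probes and the answers to all queries form a valid solution. For either problem, let $Q(n,\Delta)$ be the least positive integer $q$ such that some LCA succeeds with $q$ probes with probability at least $1-1/n$ on every input. A \emph{list probe} returns all neighbors of a vertex at once.

In the LOCAL model, the vertices have distinct identifiers in $[N]$, know $N$ and $\Delta$, and exchange messages with their neighbors in synchronous rounds. We need three known algorithms.

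\begin{lemma}\label{lem:tools}
The following can be computed deterministically.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A proper coloring with $O(\Delta^2)$ colors, by an LCA with $\Delta^{O(1)}\log^* n$ probes \textup{\citep{even2018}}.
\item For $d\in[\Delta]$, a partition of the vertices into $O((\Delta/d)^2)$ parts, each inducing a subgraph of maximum degree at most $d$, in $O(\log^* N)$ LOCAL rounds \textup{\citep{kuhn2009}}.
\item A proper coloring from given lists of size at least $\Delta+1$, in $O(\sqrt{\Delta}\log^{5/2}\Delta+\log^* N)$ LOCAL rounds \textup{\citep{fraigniaud2016}}.
\end{enumerate}
\end{lemma}

Let $X$ be a finite set. Every function $g\colon\{0,1\}^X\to\F$ is a unique linear combination of the monomials $z_Y=\prod_{x\in Y}z_x$ with $Y\subseteq X$. We identify $g$ with this polynomial and denote the coefficient of $z_Y$ by $[z_Y]g$. Given positive integer weights $w$ on $X$, the weight of $z_Y$ is $w(Y)=\sum_{x\in Y}w(x)$. The \emph{$w$-degree} of $g$ is the largest weight of a monomial of $g$, or $-\infty$ if $g=0$. If only one monomial attains it, we call that monomial \emph{leading}.

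Since $z_Yz_{Y'}=z_{Y\cup Y'}$, the $w$-degree of a product is at most the sum of the $w$-degrees of the factors. If the factors have leading monomials with pairwise disjoint variables, then the product of these monomials is the leading monomial of the product.

For $k\in\mathbb{Z}$, let $P_k$ be the space of polynomials of $w$-degree at most $k$. The bilinear form $\langle g,h\rangle=\sum_z g(z)h(z)$ is nondegenerate, and $\langle z_Y,z_{Y'}\rangle=1$ if and only if $Y\cup Y'=X$. Hence $P_k$ is orthogonal to $P_{w(X)-k-1}$. Complementing subsets shows that the dimensions of these two spaces sum to $2^{|X|}$, so
\begin{equation}\label{eq:perp}
P_k^\perp=P_{w(X)-k-1}.
\end{equation}

\section{Upper Bound via Parallel Layerings}\label{sec:upper}

Section~\ref{subsec:layer} isolates a local condition that guarantees small reach. Section~\ref{subsec:local} shows how to satisfy it in $o(\Delta/\log\Delta)$ rounds once the identifiers are small, and Section~\ref{subsec:lca} derives the LCA.

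\subsection{Layerings and Their Reach}\label{subsec:layer}

A \emph{$(p,s)$-layering} labels each vertex $v$ with a \emph{class} $c(v)\in[p]$ and a \emph{height} $h(v)\in[s]$ so that
\begin{equation}\label{eq:layer}
\sum_{\substack{u\in N(v):\ c(u)=c(v),\ h(u)\le h(v)}}2^{h(u)}<2^{h(v)}
\qquad\text{for every }v.
\end{equation}
In particular, adjacent vertices have different labels. The layers of \citet{koana2026} form a $(1,\Delta+1)$-layering, and the first half of the next proof is their doubling argument.

\begin{lemma}\label{lem:reach}
Given a $(p,s)$-layering, direct each edge toward the endpoint whose label $(c,h)$ is lexicographically smaller. This orientation is acyclic and has reach at most $(\Delta2^s)^p$.
\end{lemma}

\begin{proof}
Labels decrease along arcs, so there is no directed cycle. Let $r(v)$ be the number of directed paths that start at $v$ and stay in its class. Then $r(v)=1+\sum_u r(u)$, where $u$ ranges over the vertices in~\eqref{eq:layer}. Induction on the height gives $r(v)\le2^{h(v)}\le 2^s$.

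An arbitrary directed path consists of $i\le p$ such paths joined by $i-1$ arcs. Thus at most $\sum_{i=1}^p2^{si}\Delta^{i-1}\le(\Delta2^s)^p$ directed paths start at any vertex.
\end{proof}

\subsection{Computing a Layering in Few Rounds}\label{subsec:local}

Set
\[
s=\lceil\log^2\Delta\rceil,\qquad d=\lceil\Delta/s^2\rceil,\qquad p=d+\lceil(\Delta+1)/s\rceil.
\]
Since $p\le\Delta/s+\Delta/s^2+2$, the bound in Lemma~\ref{lem:reach} is
\begin{equation}\label{eq:reach}
(\Delta2^s)^p=2^{\Delta+O(\Delta/\log\Delta)}.
\end{equation}

\begin{proposition}\label{prop:local}
A $(p,s)$-layering can be computed deterministically in $O(\Delta^{2/3}\log^* N)$ LOCAL rounds.
\end{proposition}

\begin{proof}
Use Lemma~\ref{lem:tools}(b) to split the vertices into $O(s^4)$ parts, each inducing maximum degree at most $d$. Initially no vertex is labeled. The \emph{load} of a class $c$ at a vertex $v$ is the sum of $2^{h(u)}$ over the neighbors $u$ of $v$ that have so far received class $c$.

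The algorithm has phases $j=1,\ldots,s$. During phase $j$, a class is \emph{open} at $v$ if its load at $v$ is less than $2^j$, and \emph{closed} otherwise. Each phase treats the parts one after another. When a part is treated, its unlabeled vertices with at least $d+1$ open classes choose open classes, with adjacent vertices choosing differently. They do so by Lemma~\ref{lem:tools}(c), and they all receive height $j$. The total number of rounds is $O(s^5(\sqrt\Delta\log^{5/2}\Delta+\log^* N))=O(\Delta^{2/3}\log^* N)$.

Suppose that $v$ receives the label $(c,j)$. Its previously labeled neighbors contribute less than $2^j$ to the sum in~\eqref{eq:layer}, since $c$ was open at $v$. No neighbor receives class $c$ at the same time as $v$. No neighbor receives class $c$ later in phase $j$, since $v$ closes this class at all its neighbors. Hence~\eqref{eq:layer} holds at $v$.

Now suppose that some vertex $v$ is never labeled. Loads do not decrease, so at the end of every phase at least $p-d$ classes are closed at $v$. Fix a class $c$. Let $n_j$ be the number of neighbors of $v$ with label $(c,j)$, and put $y_j=\lfloor2^{-j}\sum_{i\le j}n_i2^i\rfloor$. Then $c$ is closed at the end of phase $j$ if and only if $y_j\ge1$. We have $y_0=0$ and $y_j=\lfloor y_{j-1}/2\rfloor+n_j$, and therefore
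\[
\sum_{j=1}^s n_j=y_s+\sum_{j=1}^{s-1}\lceil y_j/2\rceil\ge|\{j\in[s]:y_j\ge1\}|.
\]
Summing over the classes gives $|N(v)|\ge s(p-d)\ge\Delta+1$, a contradiction.
\end{proof}

\subsection{The Local Computation Algorithm}\label{subsec:lca}

To pay the factor $\log^* n$ only once, we replace the identifiers by a coloring of a power of the graph. This is a standard device; see, for example, \citet{fraigniaud2016}.

\begin{theorem}\label{thm:orientation}
There is a deterministic LCA that computes an acyclic orientation of reach at most $2^{\Delta+O(\Delta/\log\Delta)}$ using $2^{O(\Delta/\log\Delta)}\log^* n$ probes per edge.
\end{theorem}

\begin{proof}
As $\Delta$ is only an upper bound on the degrees, we may assume that it exceeds a suitable constant. Let $t=\lceil\Delta^{3/4}\rceil$, and let $G'$ join the vertices at distance at most $2t+4$ in the input graph $G$. The graph $G'$ has maximum degree $\Delta^{O(t)}$, and a probe to it can be simulated by $\Delta^{O(t)}$ probes to $G$. Lemma~\ref{lem:tools}(a) therefore colors $G'$ properly with $N=\Delta^{O(t)}$ colors, using $\Delta^{O(t)}\log^* n$ probes per vertex.

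Since $\log^* N=O(\log^*\Delta)$, the algorithm of Proposition~\ref{prop:local} for identifiers in $[N]$ takes at most $t$ rounds. Run it on $G$ with the colors as identifiers. The ball of radius $t+2$ around a vertex $v$ has distinct colors, so it is a legal input on its own. The vertex $v$ and its neighbors produce the same outputs on this ball as on $G$. Thus~\eqref{eq:layer} holds at every $v$, and we obtain a $(p,s)$-layering of $G$.

One label is determined by the colors of $\Delta^{O(t)}$ vertices, so it costs $\Delta^{O(t)}\log^* n\le 2^{O(\Delta/\log\Delta)}\log^* n$ probes. Lemma~\ref{lem:reach} and~\eqref{eq:reach} bound the reach.
\end{proof}

\begin{corollary}\label{cor:upper}
There are deterministic LCAs for MIS with $2^{\Delta+O(\Delta/\log\Delta)}\log^* n$ probes and for maximal matching with $4^{\Delta+O(\Delta/\log\Delta)}\log^* n$ probes.
\end{corollary}

\begin{proof}
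Take the orientation of Theorem~\ref{thm:orientation}, and put a vertex into the solution if and only if none of its out-neighbors is in it. By acyclicity, this defines a unique set, which is an MIS. To answer a query, explore all vertices reachable from it and evaluate the recursion on them. For maximal matching, apply this algorithm to the line graph. It has maximum degree at most $2\Delta-2$, its vertices can be named in $[n^2]$, and each probe to it costs at most $2\Delta$ probes to the input.
\end{proof}

\section{Lower Bound via Polynomial Degree}\label{sec:lower}

We prove the bound for maximal matching and then pass to line graphs. Section~\ref{subsec:dual} proves a duality lemma about a single Boolean function whose variables are split between two sides. Section~\ref{subsec:tree} applies it to the edges of a regular tree and bounds the number of edges charged to one vertex. Section~\ref{subsec:reduction} turns an LCA into an object to which these lemmas apply, and Section~\ref{subsec:conseq} collects the consequences.

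\subsection{Forcing and Delaying Polynomials}\label{subsec:dual}

Let $X$ be the disjoint union of finite sets $A$ and $B$, with positive integer weights $w$. Write $a=w(A)$ and $b=w(B)$. Fix a function $f\colon\{0,1\}^X\to\F$ and two subsets $Z_A,Z_B$ of $f^{-1}(0)$. Let $W$, $W_A$, and $W_B$ be the spaces of functions supported in $f^{-1}(0)$, $Z_A$, and $Z_B$, respectively. The map $\pi g=(1+f)g$ is a projection onto $W$. For integers $k$ and $c$, define the following subspaces of $W$:
\[
S_k=W\cap P_k,\qquad R_k=\pi P_k,\qquad K_c=\sum_{k\ge1}\bigl(R_{c-k}\cap S_{c+k}\bigr).
\]
A polynomial $g\in P_a$ with $[z_A]g=1$ is
\begin{itemize}
\item \emph{forcing for $A$} if it is supported in $f^{-1}(1)$, and
\item \emph{delaying for $A$} if it belongs to $W_A+K_a$.
\end{itemize}
The same terms for $B$ are defined with $b$, $z_B$, and $W_B$.

In our application, $f$ says whether an edge is matched, and $A$ and $B$ are the two sides of that edge. One may think of $g$ as a strategy for side $A$ whose possible outcomes form the support of $g$. A forcing strategy puts the edge into the matching. A delaying strategy keeps it out, but only narrowly: a term $\pi\delta\in R_{a-k}$ differs from $f\delta$, which is supported in $f^{-1}(1)$, only in degrees at most $a-k$.

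\begin{lemma}\label{lem:dual}
If $Z_A\cup Z_B=f^{-1}(0)$, then at least one of $A$ and $B$ has a forcing or a delaying polynomial.
\end{lemma}

\begin{proof}
The form $\langle\cdot,\cdot\rangle$ is nondegenerate on $W$. Write $U^*$ for the orthogonal complement within $W$ of a subspace $U\subseteq W$. This operation is an involution that exchanges sums and intersections. For $h\in W$ and any $g$, we have $\langle h,\pi g\rangle=\langle h,g\rangle$. Together with~\eqref{eq:perp}, this gives
\[
R_k^*=S_{a+b-k-1}\qquad\text{and hence}\qquad S_k^*=R_{a+b-k-1}.
\]
The space $W_A^*$ consists of the functions supported in $f^{-1}(0)\setminus Z_A$, so $W_A^*\subseteq W_B$.

We first show that
\begin{equation}\label{eq:K}
K_a^*\subseteq S_b+K_b.
\end{equation}
Let $y\in K_a^*=\bigcap_{k\ge1}(S_{b+k-1}+R_{b-k-1})$. For each $k\ge1$, write $y=s_k+r_k$ with $s_k\in S_{b+k-1}$ and $r_k\in R_{b-k-1}$. Then
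\[
r_k+r_{k+1}=s_k+s_{k+1}\in R_{b-k}\cap S_{b+k}\subseteq K_b.
\]
As $r_k=0$ for large $k$, summing over $k$ gives $r_1\in K_b$. Thus $y=s_1+r_1\in S_b+K_b$.

Suppose now that $A$ has no delaying polynomial. The only monomial of weight at most $a$ that contains all variables of $A$ is $z_A$. Hence $\langle g,\pi z_B\rangle=\langle g,z_B\rangle=[z_A]g$ for every $g\in S_a$. Our assumption therefore says that
\[
\pi z_B\in\bigl(S_a\cap(W_A+K_a)\bigr)^*=R_{b-1}+(W_A^*\cap K_a^*).
\]
By~\eqref{eq:K}, we can write $\pi z_B=r+h+\kappa$ with $r\in R_{b-1}$, $h\in S_b$, $\kappa\in K_b$, and $h+\kappa\in W_B$. In particular, $h\in W_B+K_b$. If $[z_B]h=1$, then $h$ is delaying for $B$.

Otherwise, use $K_b\subseteq R_{b-1}$ to write $r+\kappa=\pi\ell$ with $\ell\in P_{b-1}$. The polynomial $g=z_B+h+\ell$ lies in $P_b$ and satisfies $[z_B]g=1$ and $\pi g=0$. So it is forcing for $B$.
\end{proof}

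\subsection{Matching Rules on a Regular Tree}\label{subsec:tree}

Let $\T$ be the infinite $\Delta$-regular tree. Each edge $x$ has a variable $z_x\in\{0,1\}$, and we call $x$ \emph{present} if $z_x=1$. Give every edge length $2$. For a vertex $v$, let $w_v(x)$ be the distance from $v$ to the midpoint of $x$. For an edge $e$, let $w_e(x)$ be the distance between the midpoints of $e$ and $x$.

Let $q$ be a positive integer. A \emph{$q$-rule} assigns to each edge $e$ a Boolean function $f_e(z)$ computed by a decision tree of the following form. The tree first reads $z_e$ and outputs $0$ if $z_e=0$. Otherwise it reads at most $\Delta q$ further variables $z_x$, all with $w_e(x)\le2q$. We call $e$ \emph{selected} at $z$ if $f_e(z)=1$. The rule is \emph{exclusive at $v$} if there is no $z$ at which two edges incident with $v$ are selected. It is \emph{maximal at $e$} if, for every $z$ with $z_e=1$, the edge $e$ or an edge adjacent to it is selected.

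For an edge $e=uv$, we instantiate Section~\ref{subsec:dual} as follows. Fix $z_e=1$. Let $X$ consist of the edges $x\ne e$ with $w_e(x)\le2q+2$, weighted by $w_e$. The variables in $X$ determine $f_e$ and $f_{e'}$ for all $e'$ adjacent to $e$. Let $A$ and $B$ be the parts of $X$ on the side of $u$ and of $v$, respectively, and let $f$ be the restriction of $f_e$ to $z_e=1$. Let $Z_A$ be the set of $z\in f^{-1}(0)$ at which some other edge incident with $v$ is selected, and define $Z_B$ in the same way with $u$ in place of $v$. We say that $u$ \emph{charges} $v$ if $A$ has a forcing or a delaying polynomial. Exchanging $u$ and $v$ exchanges $(A,Z_A)$ and $(B,Z_B)$, so Lemma~\ref{lem:dual} has the following immediate consequence.

\begin{corollary}\label{cor:edge}
If a $q$-rule is maximal at $uv$, then $u$ charges $v$ or $v$ charges $u$.
\end{corollary}

The function $f$ is the sum of the indicator functions of the accepting leaves of its decision tree. Its $w_e$-degree is therefore at most
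\[
D=2\Delta q^2.
\]
Put $L=\lfloor\log D\rfloor+1$. The next lemma is the heart of the lower bound. We multiply the delaying polynomials around a vertex and show that, if three of them use the same scale, the product loses its leading monomial.

\begin{lemma}\label{lem:vertex}
If a $q$-rule is exclusive at $v$, then at most $2L+1$ neighbors charge $v$.
\end{lemma}

\begin{proof}
Let $e_j=u_jv$, for $j\in[\Delta]$, be the edges incident with $v$. Denote the objects associated with $e_j$ by $A_j$, $B_j$, $a_j$, $f_j$, and $P^j_k$, where $A_j$ lies on the side of $u_j$. The sets $A_1,\ldots,A_\Delta$ and $\{e_1,\ldots,e_\Delta\}$ are pairwise disjoint. In this proof, $\deg$ and ``leading'' refer to the weights $w_v$. Write $\alpha_j=w_v(A_j)$.

\emph{Change of weights.}
We have $w_v=w_{e_j}+1$ on $A_j$ and $w_v=w_{e_j}-1$ on $B_j$. For $Y\subseteq A_j\cup B_j$, it follows that
\[
w_v(Y)-\alpha_j=w_{e_j}(Y)-a_j-|Y\mathbin{\triangle}A_j|.
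\]
Consequently, for every integer $k$,
\begin{equation}\label{eq:shift}
g\in P^j_{a_j+k}\quad\text{implies}\quad\deg g\le\alpha_j+k.
\end{equation}
The same identity shows that every forcing or delaying polynomial for $A_j$ has leading monomial $z_{A_j}$.

\emph{Forcing neighbors.}
Suppose that $g_i$ and $g_j$ are forcing for $A_i$ and $A_j$, where $i\ne j$. The four factors of $z_{e_i}z_{e_j}g_ig_j$ have leading monomials with disjoint variables, so the product is nonzero. At a point of its support, both $e_i$ and $e_j$ are selected. This contradicts exclusivity, so at most one $A_j$ has a forcing polynomial.

\emph{Delaying neighbors.}
Let $J$ be the set of indices $j$ for which $A_j$ has a delaying polynomial $g_j$. Suppose for contradiction that $|J|\ge2L+1$. Define
\[
\chi=\prod_{j\in J}z_{e_j}\prod_{j\in[\Delta]\setminus J}(1+z_{e_j}),\qquad F=\chi\prod_{j\in J}g_j.
\]
The leading monomials of the factors again have disjoint variables, so
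\begin{equation}\label{eq:degF}
\deg F=\Delta+\sum_{j\in J}\alpha_j.
\end{equation}
We will express $F$ as a sum of polynomials of smaller degree.

First we split each $g_j$ into scales. Consider the spaces of Section~\ref{subsec:dual} for one edge. Since $f$ has $w_e$-degree at most $D$, we have $R_{a-k}\subseteq R_{a-D}\cap S_{a+D}$ for all $k\ge D$. Thus the terms with $k\le D$ already span $K_a$. Grouping the terms with $2^{r-1}\le k<2^r$ for each $r\in[L]$, we obtain
\begin{equation}\label{eq:split}
g_j=\nu_j+\sum_{r=1}^L\kappa_{j,r},\qquad
\kappa_{j,r}=(1+f_j)\delta_{j,r}\in P^j_{a_j+2^r-1},\qquad
\delta_{j,r}\in P^j_{a_j-2^{r-1}},
\end{equation}
where $\nu_j$ is supported in $Z_{A_j}$. Put $\mu_{j,r}=f_j\delta_{j,r}$, so that $\kappa_{j,r}=\delta_{j,r}+\mu_{j,r}$. By~\eqref{eq:shift},
\[
\deg\delta_{j,r}\le\alpha_j-2^{r-1},\qquad\deg\mu_{j,r}\le\alpha_j+2^r-1.
\]
Exclusivity gives $\chi f_if_j=0$, and hence $\chi\mu_{i,r}\mu_{j,r}=0$, for distinct $i,j\in J$. So for every $I\subseteq J$,
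\begin{equation}\label{eq:block}
\chi\prod_{j\in I}\kappa_{j,r}=\chi H_{I,r},\qquad\text{where}\qquad
H_{I,r}=\prod_{j\in I}\delta_{j,r}+\sum_{i\in I}\mu_{i,r}\prod_{j\in I\setminus\{i\}}\delta_{j,r}.
\end{equation}
If $|I|\ge3$, then each term of $H_{I,r}$ has at most one factor $\mu$ and at least two factors $\delta$. Therefore
\begin{equation}\label{eq:three}
\deg H_{I,r}<\sum_{j\in I}\alpha_j\qquad\text{whenever }|I|\ge3.
\end{equation}

Next we expand $F$. For a map $\rho\colon J\to[L]$ and for a tuple $\mathbf I=(I_1,\ldots,I_L)$ of pairwise disjoint subsets of $J$, let
\[
F_\rho=\chi\prod_{j\in J}\kappa_{j,\rho(j)},\qquad
F_{\mathbf I}=\chi\prod_{r=1}^L\prod_{j\in I_r}\kappa_{j,r}\prod_{j\in J\setminus(I_1\cup\cdots\cup I_L)}g_j.
\]
Substitute~\eqref{eq:split} for the factors $g_j$ of $F_{\mathbf I}$ and multiply out. At a point in the support of a resulting term, no edge incident with $v$ is selected. Indeed, the edges $e_j$ with $j\notin J$ are absent, and for each $j\in J$ the term has a factor supported in $f_j^{-1}(0)$. On the other hand, wherever $\chi\nu_j\ne0$, some edge incident with $v$ is selected. So every term containing a factor $\nu_j$ vanishes, and
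\begin{equation}\label{eq:expand}
F_{\mathbf I}=\sum_{\rho\,:\ I_r\subseteq\rho^{-1}(r)\text{ for all }r}F_\rho.
\end{equation}

Finally, we apply inclusion--exclusion. Define $c_0,c_1,\ldots\in\F$ recursively by requiring that $\sum_{i=0}^m\binom mi c_i$ equal $1$ for $m\le2$ and $0$ for $m\ge3$. Then $c_0=1$ and $c_1=c_2=0$. By~\eqref{eq:expand},
\[
\sum_{\mathbf I}\Bigl(\prod_{r=1}^Lc_{|I_r|}\Bigr)F_{\mathbf I}
=\sum_\rho F_\rho\prod_{r=1}^L\ \sum_{I\subseteq\rho^{-1}(r)}c_{|I|}=0,
\]
because $|J|\ge2L+1$ forces every $\rho$ to have a fiber of size at least $3$. On the left, the tuple of empty sets contributes $F$. In every other tuple with a nonzero coefficient, some $I_r$ is nonempty and all nonempty $I_r$ have size at least $3$. For such a tuple, \eqref{eq:block} lets us replace each product $\prod_{j\in I_r}\kappa_{j,r}$ by $H_{I_r,r}$, and~\eqref{eq:three} then gives $\deg F_{\mathbf I}<\Delta+\sum_{j\in J}\alpha_j$. This contradicts~\eqref{eq:degF}. Hence $|J|\le2L$.
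\end{proof}

\subsection{From Algorithms to Rules}\label{subsec:reduction}

An LCA run with random identifiers yields a rule whose distribution is symmetric. If the rule were always correct, a vertex would be charged at least $\Delta/2$ times on average, which Lemma~\ref{lem:vertex} forbids unless $q$ is exponential. We then amplify the resulting error by taking many copies.

\begin{theorem}\label{thm:lower}
There is a constant $\Delta_0$ with the following property. Let $\Delta\ge\Delta_0$, and let $q$ be a positive integer with
\[
q\le\min\Bigl\{2^{\Delta/9},\ \frac{\log n}{10\Delta^2}\Bigr\}.
\]
For every randomized LCA for maximal matching, there is an $n$-vertex forest of maximum degree at most $\Delta$ on which it succeeds with $q$ list probes with probability less than $1/10$.
\end{theorem}

\begin{proof}
We construct a random forest on which every deterministic algorithm with $q$ list probes fails with probability greater than $9/10$. The theorem follows by averaging over the random string, where a run that would exceed $q$ probes is stopped and given an arbitrary answer. All adjacency lists are sorted, and queries are unordered pairs. Fix a deterministic algorithm $\mathcal A$, and extend it arbitrarily so that it answers within $q$ probes on every sequence of replies.

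\emph{The rule.}
Give the vertices of $\T$ independent uniform labels $\lambda(v)\in[n]$. For an edge $e=uv$, let $f_e(z)=0$ if $z_e=0$. Otherwise, let $f_e(z)$ be the answer of the following simulation of $\mathcal A$ on the query $\{\lambda(u),\lambda(v)\}$. Initially, $u$ and $v$ are \emph{known}. If $\mathcal A$ probes the label of a known vertex $y$, we read the variables of the edges incident with $y$. The neighbors of $y$ along present edges become known, and we reply with their labels. Any other probe is \emph{stray}, and we reply with the empty list. As soon as two known vertices have the same label, we stop and output $0$.

The $i$th probe reads at most $\Delta$ variables $z_x$, all with $w_e(x)\le2i$. So for every $\lambda$, the family $(f_e)$ is a $q$-rule.

\emph{The rule is often incorrect.}
Fix a vertex $o$. Call $\lambda$ \emph{bad} if the rule is not exclusive at $o$ or is not maximal at some edge incident with $o$. Let $\beta$ be the probability that $\lambda$ is bad. The construction of the rule commutes with automorphisms of $\T$, and these preserve the distribution of $\lambda$. Hence, for each neighbor $u$ of $o$, the events ``$u$ charges $o$'' and ``$o$ charges $u$'' have the same probability. By Corollary~\ref{cor:edge}, this probability is at least $(1-\beta)/2$. Bounding the expected number of neighbors that charge $o$ by Lemma~\ref{lem:vertex}, we get
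\[
\frac{\Delta(1-\beta)}2\le2L+1+\beta\Delta.
\]
Since $q\le2^{\Delta/9}$, we have $L\le2+\log\Delta+2\Delta/9$. For large $\Delta_0$ this gives $\Delta\ge4L+3$, and hence $\beta\ge1/(3\Delta)$.

Now choose $z$ uniformly and independently of $\lambda$. Call $(\lambda,z)$ a \emph{violation} if two edges incident with $o$ are selected, or if some present edge incident with $o$ is neither selected nor adjacent to a selected edge. For bad $\lambda$, some $z$ gives a violation. It is witnessed by at most $2\Delta-1$ simulations, which together read at most $(2\Delta-1)(\Delta q+1)\le4\Delta^2q$ variables. Every assignment that agrees with $z$ on these variables also gives a violation. So a violation occurs with probability at least
\[
\gamma=\frac{2^{-4\Delta^2q}}{3\Delta}.
\]

\emph{The random forest.}
Call the $\Delta^2$ edges incident with $o$ or with a neighbor of $o$ \emph{central}. Whether $(\lambda,z)$ is a violation depends only on the simulations for central edges. These stay within the ball of radius $q+2$ around $o$, which has at most $\Delta^{q+3}$ vertices. Take $m=3/\gamma$ disjoint copies of this ball, with independent choices of $(\lambda,z)$. They have at most $M=m\Delta^{q+3}$ vertices in total. For large $\Delta_0$ we have $M\le2^{5\Delta^2q}/10$, and so $M^2/n\le1/100$.

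If all labels are distinct, let $G$ be the forest on $[n]$ formed by the present edges of the copies, with each vertex named by its label and all unused names isolated. Otherwise, let $G$ be edgeless. Consider three events.
\begin{itemize}
\item No copy is a violation. This has probability at most $(1-\gamma)^m\le e^{-3}<1/20$.
\item Two labels coincide. This has probability at most $M^2/n\le1/100$.
\item In the simulation for a central edge of some copy, a stray probe equals the label of a vertex of some copy. Condition on all variables $z$ and on the history of this one simulation before the probe. The labels of the vertices not yet known to it are still uniform, so the probe hits one of them with probability at most $M/n$. There are at most $m\Delta^2q\le M$ probes to consider, so the event has probability at most $1/100$.
\end{itemize}
With probability greater than $9/10$, none of the three occurs. In that case, the simulation for each present central edge is exactly the run of $\mathcal A$ on $G$. The violation then shows that the answers of $\mathcal A$ do not form a maximal matching of $G$.
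\end{proof}

\subsection{Consequences}\label{subsec:conseq}

\begin{corollary}\label{cor:lower}
For both MIS and maximal matching,
\[
Q(n,\Delta)=\Omega\Bigl(\min\Bigl\{2^{\Delta/18},\ \frac{\log n}{(\log\log n)^2}\Bigr\}\Bigr).
\]
The bound also holds for list probes and success probability $2/3$. For maximal matching, it holds on forests, with $2^{\Delta/9}$ in place of $2^{\Delta/18}$.
\end{corollary}

\begin{proof}
We may assume that $n$ and $\Delta$ are large, since otherwise the bound is a constant. For maximal matching, apply Theorem~\ref{thm:lower} with the degree bound $\Delta'=\min\{\Delta,\lceil9\log\log n\rceil\}$, and note that $2^{\Delta'/9}\ge\min\{2^{\Delta/9},\log n\}$.

For MIS, consider a forest on $\lfloor\sqrt n\rfloor$ vertices of maximum degree at most $\lfloor\Delta/2\rfloor+1$. Fix an injection from its vertex pairs into $[n]$. Its line graph, padded with isolated vertices, is then a graph on $[n]$ of maximum degree at most $\Delta$. An MIS of this graph restricts to a maximal matching of the forest, and a list probe to it can be simulated by two list probes to the forest. So the bound for MIS follows from the bound for maximal matching.
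\end{proof}

We can now answer the two questions of the introduction.

\begin{theorem}\label{thm:main}
The following statements hold for both MIS and maximal matching.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A deterministic LCA achieves $2^{O(\Delta)}\log^* n$ probes. Conversely, fix $\varepsilon\in(0,1)$. If $Q(n,\Delta)\le\varphi(\Delta)(\log n)^{1-\varepsilon}$ for all $n$ and $\Delta$, then $\varphi(\Delta)\ge2^{\Omega(\Delta)}$. Thus the optimal factor in front of $\log^* n$ is $2^{\Theta(\Delta)}$, with or without randomization.
\item If $Q(n,\Delta)\le\Delta^{O(1)}\psi(n)$ for all $n$ and $\Delta$, then $\psi(n)\ge\log n/(\log\log n)^{O(1)}$.
\item If $\log^* n\le\Delta\le\log n$, then $Q(n,\Delta)=\min\{2^\Delta,\log n\}^{\Theta(1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The algorithm in (a) is that of Corollary~\ref{cor:upper}. For the converse, choose $n$ with $\log n=\lceil2^{\Delta/18}\rceil$. Corollary~\ref{cor:lower} gives $Q(n,\Delta)=\Omega(\log n/\Delta^2)$, so $\varphi(\Delta)=\Omega(2^{\varepsilon\Delta/18}/\Delta^2)$. For (b), apply Corollary~\ref{cor:lower} with $\Delta=\lceil18\log\log n\rceil$.

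The lower bound in (c) is Corollary~\ref{cor:lower}. In the stated range, Corollary~\ref{cor:upper} gives $Q(n,\Delta)\le2^{O(\Delta)}$. \citet{ghaffari2022} proved that $Q(n,\Delta)\le\Delta^{O(1)}\log n$ for both problems, which in this range is $(\log n)^{O(1)}$.
\end{proof}

\section{Conclusion}

An LCA for MIS or maximal matching must pay either a factor exponential in $\Delta$ or a factor of nearly $\log n$, and either payment is enough. The base of the exponential remains to be found; for MIS, it lies between $2^{1/18}$ and $2$. Our lower bound for MIS uses line graphs of forests, and we do not know whether it holds on forests themselves. Finally, our hard instances have size exponential in the number of probes, so they do not decide whether a deterministic LCA can achieve $\poly(\Delta,\log n)$ probes.

\end{document}
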